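\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}~#1.}

\begin{document}

\title{Superdiffusive Phase of Self-Repelling Random Walks\\ with Fading Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute an anomalous size exponent exactly for a self-repelling nearest neighbour polymer on $\Z^d$, $d=1,2,3$. In the model, a return to a site after $j$ steps costs an energy $\beta j^{-b}$. For small $\beta$ and for $b$ slightly below $2-d/2$, we prove that the end-to-end distance is of order $n^\nu$ with $\nu=(2-b)/d>1/2$, as predicted by Caracciolo, Parisi and Pelissetto. Under a small stretching force $h$ the speed is of order $|h|^{1/\nu-1}$, which is Pincus' law. For $b=2-d/2$ the end-point obeys a central limit theorem on the scale $\sqrt n(\log n)^{1/d}$. The proof is a self-contained renormalisation of transfer operators, in which the memory of the walk is enlarged one scale at a time.
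\end{abstract}

\section{Introduction and results}

A self-repelling polymer of $n$ monomers is expected to have a size $n^\nu$, with $\nu>1/2$ in low dimensions. According to Pincus \cite{Pincus}, the same exponent governs its response to a small force $h$: the extension per monomer should be of order $|h|^{1/\nu-1}$.

Ioffe and Velenik \cite{IV08} gave a complete description of repulsive polymers under a \emph{fixed} force $h\neq0$. Their Ornstein--Zernike estimates degenerate as $h\to0$. In the review \cite{IV10} they single out Pincus' law as an open problem, and note that the very existence of $\nu$ is unknown in general.

The exponent is known to be $1$ for the Domb--Joyce model on $\Z$ \cite{GdH}, and $1/2$ for the self-avoiding walk in $d\ge5$ \cite{HS}. On the honeycomb lattice, the value $3/4$ and the corresponding small-force exponent are the subject of recent preprints \cite{OAI}. On $\Z^3$, the self-avoiding walk is known to be sub-ballistic \cite{DH,APPP}. For weakly self-avoiding walks with heavy-tailed steps, Slade \cite{Slade18} computed a non-classical susceptibility exponent to first order in the distance from the upper critical dimension. We know of no nearest neighbour polymer measure on $\Z^3$ for which an exponent $\nu\in(1/2,1)$ has been determined.

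This paper does so for the version of the Domb--Joyce model introduced in \cite{CPP}, in which the penalty for a self-intersection decays with the length of the loop. At weak coupling and near the boundary of the diffusive phase, we prove that:
\begin{itemize}
\item The exponent $\nu$ exists, exceeds $1/2$, and is exactly $(2-b)/d$.
\item The whole crossover from diffusive to anomalous behaviour follows one explicit formula, up to a small relative error.
\item Pincus' law holds with the same $\nu$.
\item On the boundary itself there is a central limit theorem with an explicit logarithmic correction.
\end{itemize}

\subsection{Class of models}
For a nearest neighbour path $\gamma=(\gamma(0),\dots,\gamma(n))$ on $\Z^d$ with $\gamma(0)=0$, set $D(\gamma)=\gamma(n)$ and
\begin{equation}\label{Phi}
\Phi(\gamma)=\beta\sum_{0\le s<t\le n}(t-s)^{-b}\,\one_{\{\gamma(s)=\gamma(t)\}} .
\end{equation}
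We call $t-s$ the \emph{lag} of the pair. The polymer measure with force $h\in\R^d$ and its free energy are
\[
\PP_n^h(\gamma)=\frac{(2d)^{-n}\e^{-\Phi(\gamma)+(h,D(\gamma))}}{Z_n^h},\qquad
\Lambda(h)=\lim_{n\to\infty}\frac1n\log Z_n^h .
\]
The limit exists by sub-multiplicativity, and $\Lambda$ is finite, even and convex. We drop $h$ from the notation when it is zero. By the usual large deviation upper bound, $D/n$ concentrates exponentially under $\PP_n^h$ near the subdifferential $\partial\Lambda(h)$. The elements of $\partial\Lambda(h)$ are thus the possible speeds. Throughout we assume:

\smallskip\noindent
{\bf (M)}\quad $d\in\{1,2,3\}$, $\beta>0$, and $b=2-\frac d2-\eps$ with $0\le\eps\le\frac14$.

\subsection{Predictions and earlier results}
For $b=0$, \eqref{Phi} is the Domb--Joyce model. Caracciolo, Parisi and Pelissetto \cite{CPP} predicted that $\nu=1/2$ for $b>2-d/2$, and that $\nu=(2-b)/d$ for smaller $b$, until the self-avoiding value is reached; see also \cite[Chapter~5]{dH}. They used the Gaussian variational method of \cite{dC}, which is also believed to give exact exponents for interactions of long spatial range \cite{BMPY}.

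Van der Hofstad, den Hollander and Slade \cite{HHS} proved the diffusive part of the prediction, for small $\beta$, by the lace expansion. Kennedy \cite{Kennedy} proved ballistic behaviour for $d=1$, $b<1$ and large $\beta$. Superdiffusive lower bounds for a different class of repulsions were obtained in \cite{SS}. To our knowledge the intermediate regime and its boundary have remained open, even for $d=1$.

\subsection{Main result}
Define the swelling factor
\begin{equation}\label{sn}
s_n=\Bigl(1+a_d\,\beta\sum_{j=1}^n j^{\eps-1}\Bigr)^{1/d},\qquad a_d=\frac d2\Bigl(\frac d{2\pi}\Bigr)^{d/2}.
\end{equation}
Let $p_n$ be the law of simple random walk after $n$ steps. Write $p_{n,v}$ for $p_{n'}$, where $n'$ is the largest integer $\le vn$ with the parity of $n$. For $h\ne0$, let $n(h)$ be the least $n$ with $s_n\sqrt n\,|h|\ge1$. This is the number of monomers in a Pincus blob.

\begin{theorem}\label{main}
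Assume {\bf (M)} and let $\eta\in(0,1)$. There exist $\eps_0,h_0>0$, depending only on $d$ and $\eta$, such that the following holds whenever $\eps\le\eps_0$ and $\beta\le\eps_0$.

\smallskip\noindent
1) For every $n\ge1$,
\[
\Bigl|\frac{\EE_n|D|^2}{n s_n^2}-1\Bigr|\le\eta,\qquad
\sum_z\bigl|\PP_n(D=z)-p_{n,s_n^2}(z)\bigr|\le\eta .
\]
Moreover, $\EE_n\e^{|D|/(s_n\sqrt n)}\le C(d)$ and $\max_z\PP_n(D=z)\le C(d)(s_n\sqrt n)^{-d}$.

\smallskip\noindent
2) For every $0<|h|\le h_0$ and $v\in\partial\Lambda(h)$, with $\bar v_h=s_{n(h)}^2h/d$,
\[
\Bigl|\Lambda(h)-\Lambda(0)-\tfrac12(\bar v_h,h)\Bigr|\le\eta\,(\bar v_h,h),\qquad |v-\bar v_h|\le\eta|\bar v_h| .
\]
\end{theorem}

If $\eps>0$, then $s_n\asymp n^{\eps/d}$. Consequently, as $n\to\infty$ and $h\to0$,
\[
\EE_n|D|^2\asymp n^{2\nu},\qquad \Lambda(h)-\Lambda(0)\asymp|h|^{1/\nu},\qquad |v|\asymp|h|^{1/\nu-1},
\qquad\text{where }\ \nu=\frac12+\frac\eps d=\frac{2-b}d .
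\]
Although $\eps$ is small, this is the exact value of $\nu$ and not the beginning of an expansion. On the boundary of the diffusive phase the errors vanish in the limit.

\begin{theorem}\label{critical}
Let $d\in\{1,2,3\}$ and $b=2-d/2$, and let $\beta>0$ be small enough. As $n\to\infty$,
\[
\EE_n|D|^2\sim n\,(a_d\beta\log n)^{2/d}\qquad\text{and}\qquad\sum_z\bigl|\PP_n(D=z)-p_{n,s_n^2}(z)\bigr|\to0 .
\]
\end{theorem}

\begin{remark}
We do not cover the whole range of $b$ in the prediction of \cite{CPP}, nor large $\beta$. In particular, nothing is claimed about the Domb--Joyce model itself. For $\eps>0$ we confine $n^{-2\nu}\EE_n|D|^2$ to a narrow window, but we do not prove that it converges.
\end{remark}

The proof follows the walk in which only lags up to $\tau$ are penalised. This walk is a finite Markov chain, with some asymptotic variance $\sigma_\tau^2$. The typical energy that it ignores at lags comparable to $\tau$ is the running coupling $g=\beta\tau^\eps\sigma_\tau^{-d}$. As long as $g$ is small, enlarging the memory is a small perturbation, and it increases $\sigma_\tau^2$ by a relative amount of order $g$. This increase is just what keeps $g$ small.

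Induction on the memory goes back to \cite{Slade87}. Working with a large scale ratio and a small running coupling is standard in constructive renormalisation \cite{BMS,Slade18}. We also use the weighted supremum norms of \cite{MT} and the spectral method for limit theorems \cite{HH}. No lace expansion or field representation is needed.

\section{Walks with finite memory}

\subsection{The Markov chain}
A \emph{word} is a finite sequence of unit steps. We identify it with the path it traces, and write $xw$ for concatenation. Let $\cB_\tau$ be the finite-dimensional space of complex functions of a word that depend only on its last $\tau$ steps (on the whole word, if it is shorter).

Let $\Phi_\tau$ be the part of \eqref{Phi} with lags at most $\tau$, and let $\Lambda_\tau$ be the corresponding free energy. By Perron--Frobenius theory $\Lambda_\tau$ is real analytic, and by symmetry its Hessian at $0$ is $\sigma_\tau^2$ times the identity. Put
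\[
T(x,w)=(2d)^{-|w|}\exp\bigl\{-\Phi_\tau(xw)+\Phi_\tau(x)-|w|\Lambda_\tau(0)\bigr\}.
\]
There is a positive $\psi\in\cB_\tau$ with $\sum_{|w|=m}T(x,w)\psi(xw)=\psi(x)$ for all $x$ and $m$. On words of length $\tau$ it is the Perron eigenvector, and on shorter words it is defined by this identity with $m=\tau$. Hence
\[
P_x(w)=T(x,w)\,\psi(xw)/\psi(x)
\]
is the law of a Markov chain with past $x$. Under $P_x$ we write $\gamma$ for the future path, started at $0$, and $x_m$ for $x$ followed by the first $m$ steps. Let $\pi$ be the stationary law of the past; it acts on every $\cB_{\tau'}$.

Set $\chi=1/\psi$, normalised by $\pi(\chi)=1$. Then $\psi(x)=\lim_m\sum_{|w|=m}T(x,w)$. Since $T(x,w)\le T(\emptyset,w)$, the function $\chi$ is minimal at the empty word, so that $\chi(\emptyset)\le1$.

Let $U_m$ be the energy of $(\gamma(0),\dots,\gamma(m))$ at lags larger than $\tau$. The full polymer measure is
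\begin{equation}\label{rep}
\PP_n\ \propto\ \chi(x_n)\,\e^{-U_n}P_\emptyset .
\end{equation}

\subsection{Regular scales}
Some pasts obstruct the future severely, so uniform bounds are not available. We measure everything against a weight $V\in\cB_\tau$, $V\ge1$. Set $\|f\|=\sup|f|/V$, and use the same symbol for the induced norms of operators and functionals. The operator $f'\mapsto l(f')f$ is denoted by $f\otimes l$. For a function $F\ge0$ of the first $m$ steps, put
\[
\av F_m=\sup_x\frac{E_x[F\,V(x_m)]}{V(x)} .
\]
These brackets satisfy the inequalities of H\"older and Minkowski, and they are sub-multiplicative over consecutive time intervals.

We also use kernels $K(x;y,z)$, where $y$ is the final state and $z\in\Z^d$ is the displacement. They compose by summation in the state and convolution in $z$. Their norms are
\[
\|K\|_1=\sup_x\frac1{V(x)}\sum_{y,z}|K(x;y,z)|V(y),\qquad
\|K\|_\infty=\sup_x\frac1{V(x)}\sum_y\sup_z|K(x;y,z)|V(y).
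\]
In the bound for $\|KK'\|_\infty$ by a product of norms, either factor may be measured in $\|\cdot\|_\infty$ and the other in $\|\cdot\|_1$. For $m\ge\tau$ and words $y$ of length $\tau$, let
\[
K_m(x;y,z)=P_x\bigl(x_m\text{ ends with }y,\ \gamma(m)=z\bigr),\qquad G_m(x;y,z)=\pi(y)\varphi_m(z),
\]
where $\varphi_m=p_{m,d\sigma^2}$ and $\sigma=\sigma_\tau$.

Suppose that $F\ge0$ depends on the steps in $(a,a']$ only through their sum $z$, where $a'-a\ge\tau$. Suppose also that $\sum_zF\le F_1F_2$, with $F_1$ a function of the steps before $a$ and $F_2$ a function of those after $a'$. The Markov property gives the \emph{gap bound}
\begin{equation}\label{gap}
\av F_m\le\av{F_1}_a\,\|K_{a'-a}\|_\infty\,\av{F_2}_{m-a'} .
\end{equation}
It extends by linearity to sums of products $F_1F_2$.

Finally, for a time interval $I$ let
\[
Q_I=\#\{(t_1,\dots,t_4)\in I^4:\ \gamma(t_1)-\gamma(t_2)=\gamma(t_3)-\gamma(t_4)\}
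=\int_{[-\pi,\pi]^d}\Bigl|\sum_{t\in I}\e^{i(\theta,\gamma(t))}\Bigr|^4\frac{d\theta}{(2\pi)^d}.
\]
By H\"older's inequality, the same equation has at most $\frac14\sum_aQ_{I_a}$ solutions with $t_a\in I_a$.

The induction has four parameters $B,\delta,M,C_*$, to be fixed in this order; $M$ is a large integer. Given $\tau$, set
\[
\ell=M\tau,\qquad R=\sigma\sqrt\ell,\qquad g=\beta\tau^\eps\sigma^{-d}.
\]
Split $U_m=U_m^{\rm near}+U_m^{\rm far}$ according to whether the lag is at most $M\ell$ or larger. We call $\tau$ \emph{regular} if $d\sigma^2\ge1/2$ and there is a weight $V$ such that:

\smallskip\noindent
{\bf (H1)} $\chi\le V$, $\pi(V)\le6$ and $V(\emptyset)\le6$.

\smallskip\noindent
{\bf (H2)} $\av{\e^{|\gamma(t)|/R}}_m\le B$ for $\ell\le m\le2\ell$ and $0\le t\le m$.

\smallskip\noindent
{\bf (H3)} $\|K_m-G_m\|_1\le\delta$ and $\|K_m\|_\infty\le BR^{-d}$ for $\ell\le m\le2\ell$.

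\smallskip\noindent
{\bf (H4)} $\av{Q_{[0,\ell]}}_\ell\le B\ell^4R^{-d}$.

\smallskip\noindent
{\bf (H5)} $\av{(U_m^{\rm near})^2}_m\le C_*g^2$ for $\ell\le m\le5M\ell$.

\smallskip
Constants $C_0,c_0,c$ depend \emph{only on $d$}. Constants $C$ and the implicit constants in $O(\cdot)$ may also depend on $B$ and $\delta$. Constants $C_N$ and $O_N(\cdot)$ may depend on all four parameters and on a ratio $N$ of time scales. None of them depends on $\tau$, $\beta$ or $\eps$. For the rest of this section and in Section~\ref{enlarge}, $\tau$ is regular.

\subsection{Gaussian behaviour beyond a regular scale}
For $\zeta\in\mathbb C^d$ define $\Pi_\zeta^mf(x)=E_x[\e^{(\zeta,\gamma(m))}f(x_m)]$, the pairing being bilinear. By {\bf (H3)}, $\|\Pi_0^m-1\otimes\pi\|\le\delta$ on $\cB_\tau$ for $\ell\le m\le2\ell$. These differences multiply, and $\|1\otimes\pi\|\le6$. Hence
\begin{equation}\label{seven}
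\av1_m=\|K_m\|_1\le7\qquad\text{and}\qquad\|K_m\|_\infty\le7BR^{-d}\qquad\text{for all }m\ge\ell .
\end{equation}

By {\bf (H2)}, $\|\Pi^\ell_\zeta-\Pi_0^\ell\|\le C_0B|\zeta|R$ when $|\zeta|R\le1/2$. We may therefore apply Lemma~\ref{kato} of the Appendix. It gives a number $\theta_0=\theta_0(B)>0$, the same for all small $\delta$, such that for $|\zeta|R\le\theta_0$ and $m\ge\ell$,
\begin{equation}\label{spec}
\Pi_\zeta^m=\e^{m\Psi(\zeta)}r_\zeta\otimes l_\zeta+O(2^{-m/\ell})\quad\text{on }\cB_\tau,
\qquad\|r_\zeta-1\|+\|l_\zeta-\pi\|\le C|\zeta|R .
\end{equation}
Here $\Psi$, $r_\zeta$ and $l_\zeta$ are analytic and $l_\zeta(r_\zeta)=1$. Since $\Pi^1_\zeta$ commutes with $\Pi_\zeta^\ell$, the vectors $r_\zeta$ and $l_\zeta$ are right and left eigenvectors of $\Pi_\zeta^1$; the eigenvalue defines $\e^{\Psi(\zeta)}$. For real $h$ we have $\Psi(h)=\Lambda_\tau(h)-\Lambda_\tau(0)\ge0$. By Cauchy's estimates, decreasing $\theta_0$ if necessary,
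\begin{equation}\label{quad}
\bigl|\ell\Psi(\zeta)-\tfrac12R^2(\zeta,\zeta)\bigr|\le C(|\zeta|R)^3\le\tfrac14|\zeta|^2R^2 .
\end{equation}

The next lemma says that on longer time scales the bounds in {\bf (H2)}--{\bf (H4)} hold with constants that no longer involve $B$.

\begin{lemma}\label{gauss}
Given $B$, one can choose $\delta$ and $N_0$ so that, for $m\ge N_0\ell$:

\smallskip\noindent
(a) $\av{\e^{4|\gamma(t)|/(\sigma\sqrt m)}}_m\le C_0$ for $0\le t\le m$.

\smallskip\noindent
(b) $\|K_m-G_m\|_\infty=o(1)(\sigma^2m)^{-d/2}$ and $\|K_m-G_m\|_1=o(1)$. In particular, $\|K_m\|_\infty\le C_0(\sigma^2m)^{-d/2}$.

\smallskip\noindent
(c) $\av{Q_{[0,m]}}_m\le C_0m^4(\sigma^2m)^{-d/2}$ if $m$ is a multiple of $\ell$.

\smallskip\noindent
Here $o(1)\to0$ as $m/\ell\to\infty$, uniformly in $M$, $\tau$, $\beta$ and $\eps$.
\end{lemma}

\begin{proof}
(a) It suffices to bound $\av{\e^{(\zeta,\gamma(t))}}_m$ for real $\zeta$ with $|\zeta|=4\sqrt d/(\sigma\sqrt m)$. Cut $[0,m]$ into $j\ge0$ intervals of length $\ell$, then one interval of length in $[\ell,2\ell)$ that contains $t$, then further intervals of length $\ell$. The first part contributes $\|\Pi_\zeta^{j\ell}\|$, which is at most $C_0$ by Lemma~\ref{kato} and \eqref{quad}. The middle interval contributes at most $7+C_0B|\zeta|R\le8$, and the last part at most $7$.

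(b) Write $m=m'+j\ell$ with $m'\in[\ell,2\ell)$, and $K_\ell=G_\ell+H$. Then
\[
K_m-G_m=K_{m'}H^j+J,\qquad J=K_{m'}(K_\ell^j-H^j)-G_m ,
\]
and $\|K_{m'}H^j\|_\infty\le BR^{-d}\delta^j$. We take Fourier transforms in $z$. All values of $z$ in the support of $J$ have the same parity, so
\[
\|J\|_\infty\le C_0\int_{\mathbb T}\|\hat J(\theta)\|\,d\theta,\qquad\mathbb T=\{\theta\in[-\pi,\pi]^d:|\theta_1|\le\pi/2\}.
\]
On $\mathbb T$ we have $|\hat\varphi_n(\theta)|\le\e^{-c\sigma^2n|\theta|^2}$ for $n\ge\ell$.

If $|\theta|R\le\theta_0$, then $\hat J=\Pi^m_{i\theta}-\hat\varphi_m\,1\otimes\pi+O(\delta^j)$. By \eqref{spec} and \eqref{quad},
\[
\|\hat J(\theta)\|\le6\bigl|\e^{m\Psi(i\theta)}-\hat\varphi_m(\theta)\bigr|+C|\theta|R\,\e^{-\sigma^2m|\theta|^2/4}+C2^{-j}.
\]
In the variable $u=\sigma\sqrt m\,\theta$, both $\e^{m\Psi(i\theta)}$ and $\hat\varphi_m(\theta)$ are dominated by $\e^{-c|u|^2}$, and both tend to $\e^{-|u|^2/2}$ locally uniformly. So this region contributes $o(1)(\sigma^2m)^{-d/2}$.

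If $|\theta|R>\theta_0$, expand $(\hat G_\ell+\hat H)^j$ and use $\|\hat G_\ell^{\,k}\|\le6|\hat\varphi_\ell|^k$ for each maximal run of factors $\hat G_\ell$. This gives
\[
\|\hat K_\ell^j-\hat H^j\|\le6\bigl[(|\hat\varphi_\ell|+6\delta)^j-(6\delta)^j\bigr]\le6j\,|\hat\varphi_\ell|\,(\e^{-c\theta_0^2}+6\delta)^{j-1}.
\]
Choose $\delta$ so small that $\e^{-c\theta_0^2}+6\delta<1$. This region then contributes at most $CR^{-d}$ times a quantity exponentially small in $j$, and so does the term $\hat G_m$. This proves the first estimate. For the second, sum the first over $|z|\le A\sigma\sqrt m$, bound the rest by (a), and let $A\to\infty$.

(c) Let $m=j\ell$ and cover $[0,m]$ by the blocks $[(i-1)\ell,i\ell]$. Suppose that the four times lie in blocks with ordered indices $i_1\le i_2\le i_3\le i_4$, and put $q=\max(i_2-i_1,i_4-i_3)$. At most $C_0j^2(q+1)$ choices of blocks have a given $q$.

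In the equation defining $Q$, the displacement between blocks $i_1$ and $i_2$ appears with coefficient $\pm1$, whatever the order of the four times. The same holds for the displacement between blocks $i_3$ and $i_4$. Let $N_1$ be a threshold for the last bound in (b). If $q>N_1$, then \eqref{gap} and \eqref{seven} bound the contribution of one choice of blocks by $C_0\ell^4R^{-d}q^{-d/2}$. If $q\le N_1$, then {\bf (H4)} bounds it by $49B\ell^4R^{-d}$. Altogether,
\[
\av{Q_{[0,m]}}_m\le C_0\,\ell^4R^{-d}\bigl(j^{4-d/2}+BN_1^2j^2\bigr).
\]
Since $d<4$, the first term dominates for large $j$.
\end{proof}

From now on $M\ge2N_0$.

\subsection{Size of the omitted energy}
\begin{lemma}\label{energy}
For $\ell\le m\le N\ell$ we have $\av{U_m^2}_m\le C_Ng^2$. Moreover, $\av{(U_m^{\rm far})^2}_m\le CM^2N^4g^2$, a bound that does not involve $C_*$.
\end{lemma}

\begin{proof}
For $m\le5M\ell$ the near part is covered by {\bf (H5)}. For larger $m$, each pair with lag at most $M\ell$ lies in $[m-4M\ell,m]$ or in one of the windows $[iM\ell,(i+2)M\ell]\subset[0,m-\ell]$. Apply {\bf (H5)} in each window, \eqref{seven} outside it, and Minkowski's inequality.

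The far part vanishes unless $m>M\ell$. In that case cover $[0,m]$ by the blocks $[i\ell,(i+1)\ell]\subset[0,m-\ell]$, together with $[m-2\ell,m-\ell]$ and $[m-\ell,m]$. Two blocks $I$ and $J$ that contain a far pair are separated by a gap of length at least $\ell$. Let $X$ be the number of pairs $(s,t)\in I\times J$ with $\gamma(s)=\gamma(t)$, and let $z$ be the displacement over the gap. Then
\[
\sum_zX^2=\#\{(s,s',t,t')\in I^2\times J^2:\gamma(s)-\gamma(s')=\gamma(t)-\gamma(t')\}\le\tfrac12(Q_I+Q_J).
\]
By \eqref{gap}, \eqref{seven} and {\bf (H4)}, $\av{X^2}_m\le C\ell^4R^{-2d}$. Each intersection counted in $U_m^{\rm far}$ costs at most $\beta\ell^{-b}$, and $\beta\ell^{2-b}R^{-d}=M^\eps g$. Minkowski's inequality over the pairs of blocks concludes the proof.
\end{proof}

\section{Enlarging the memory}\label{enlarge}

Let $\tau'\ge M\ell$ be a multiple of $\ell$, and put $N=M\tau'/\ell$. Objects associated with the memory $\tau'$ carry a prime. Unless stated otherwise, norms are still taken with the old weight $V$. We write $\omega$ for any quantity bounded by $o_M(1)+C_Ng$, where $o_M(1)\to0$ as $M\to\infty$, uniformly in $\tau$, $\tau'$, $\beta$ and $\eps$. The statements of this section hold when $M$ is large and $g$ is small, depending on $N$.

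\subsection{The perturbed transfer operator}
For a past $x$ and a continuation $w$, let $W=(\Phi_{\tau'}-\Phi_\tau)(xw)-(\Phi_{\tau'}-\Phi_\tau)(x)\ge0$ be the newly included energy. Put $\kappa=\Lambda_\tau(0)-\Lambda_{\tau'}(0)\ge0$. Let $\tilde\psi$ be the multiple of $\psi'/\psi$ with $\pi(\tilde\psi)=1$. Then
\begin{equation}\label{change}
P'_x(w)=P_x(w)\,\e^{-W+\kappa|w|}\,\tilde\psi(xw)/\tilde\psi(x).
\end{equation}
On $\cB_{\tau'}$ define
\[
\tilde\Pi_\zeta^mf(x)=E_x\bigl[\e^{-W+(\zeta,\gamma(m))}f(x_m)\bigr],
\]
where $W$ refers to the first $m$ steps. Let $\tilde K_m(x;y,z)$ be the corresponding kernel at $\zeta=0$, with $y$ of length $\tau'$.

The energy $W$ need not be small, because the given past may be unfavourable. However, the past only enters through the energy $W^{\rm in}$ collected during the first $\tau'$ steps. Put $f_0(x)=E_x\e^{-W^{\rm in}}\in(0,1]$.

\begin{lemma}\label{rankone}
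We have $\pi(f_0)\ge1-C_Ng$ and $f_0(\emptyset)\ge1-C_Ng$. For $M\tau'\le m\le2M\tau'$,
\[
\bigl\|\tilde K_m(x;y,z)-f_0(x)\pi(y)\varphi_m(z)\bigr\|_1\le\omega .
\]
\end{lemma}

\begin{proof}
For the empty past, $W^{\rm in}\le U_{\tau'}$. A stationary past can be produced by running the stationary chain for $\tau'$ steps, and then $W^{\rm in}\le U_{2\tau'}$. The first two bounds now follow from Lemma~\ref{energy} and {\bf (H1)}.

Since $0\le W-W^{\rm in}\le U_m$, replacing $W$ by $W^{\rm in}$ changes $\tilde K_m$ by at most $C_Ng$. Cut $[0,m]$ into three intervals of lengths $\tau'$, $m_1=m-2\tau'$ and $\tau'$. By Lemma~\ref{gauss}(b) and \eqref{seven}, replacing $K_{m_1}$ by $G_{m_1}$ on the middle interval costs $o_M(1)$. The resulting kernel is
\[
\pi(y)\,E_x\bigl[\e^{-W^{\rm in}}\varphi_{m_1}\bigl(z-\gamma(\tau')-D(y)\bigr)\bigr].
\]
By Lemma~\ref{gauss}(a), both $\av{|\gamma(\tau')|}_{\tau'}$ and $\pi(|D(y)|V(y))$ are at most $C_0\sigma\sqrt{\tau'}$. By \eqref{smooth}, replacing the shifted $\varphi_{m_1}$ by $\varphi_m(z)$ therefore costs at most $C_0M^{-1/2}$.
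\end{proof}

Thus $\tilde\Pi_0^m$ is within $\omega$ of the rank one projection $f_0\otimes\pi/\pi(f_0)$. By \eqref{change}, $\tilde\psi$ is a positive eigenfunction of $\tilde\Pi_0^m$, so its eigenvalue $\e^{-\kappa m}$ is the spectral radius. Let $\tilde\pi$ be the corresponding left eigenvector, with $\tilde\pi(\tilde\psi)=1$. Lemma~\ref{kato} and \eqref{change} give
\begin{equation}\label{eigen}
\|\tilde\psi-f_0\|\le\omega,\qquad\|\tilde\pi-\pi\|\le\omega,\qquad\pi'(y)=\tilde\pi(y)\tilde\psi(y).
\end{equation}

\subsection{Flow of the variance}
For $|\zeta|R\le\theta_0$ and $j\ge1$ define
\begin{equation}\label{ej}
e_j(\zeta)=\beta j^{-b}\,\e^{-j\Psi(\zeta)}\,l_\zeta\Bigl(x\mapsto E_x\bigl[\one_{\{\gamma(j)=0\}}r_\zeta(x_j)\bigr]\Bigr).
\end{equation}
For real $\zeta$ this is the mean energy per step at lag $j$ under the stationary chain of memory $\tau$ with force $\zeta$. It does not depend on $\tau'$.

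\begin{lemma}\label{firstorder}
Let $m=M\tau'$. The function $\Lambda_{\tau'}$ extends analytically to $|\zeta|\le c_0/(\sigma\sqrt m)$, and on this ball
\[
\Bigl|\sum_{\tau<j\le\tau'}e_j\Bigr|\le\frac{C_Ng}m,\qquad
\Bigl|\Lambda_{\tau'}-\Lambda_\tau+\sum_{\tau<j\le\tau'}e_j\Bigr|\le\frac{C_Ng^{3/2}}m .
\]
\end{lemma}

\begin{proof}
We work on $\cB_{\tau'}$ and abbreviate $\Pi=\Pi_\zeta^m$, $\tilde\Pi=\tilde\Pi_\zeta^m$, $\Delta=\tilde\Pi-\Pi$, $\lambda=\e^{m\Psi(\zeta)}$ and $r=r_\zeta$. Let $Af(x)=E_x[W\e^{(\zeta,\gamma(m))}f(x_m)]$.

\step1 Extend $l_\zeta$ to $\cB_{\tau'}$ by $l=\e^{-\tau'\Psi(\zeta)}l_\zeta\Pi_\zeta^{\tau'}$. By \eqref{spec} and Lemma~\ref{gauss}(a),
\[
\|l-\pi\|=o_M(1),\qquad l\Pi=\lambda l,\qquad\|\Pi-\lambda\,r\otimes l\|=o_M(1).
\]
For small $c_0$, $\lambda$ is close to $1$, so $\lambda-\Pi$ has a bounded inverse on the kernel of $l$.

By Lemma~\ref{gauss}(a), $\|\tilde\Pi-\tilde\Pi_0^m\|\le C_0c_0$. For small $c_0$, Lemmas~\ref{rankone} and~\ref{kato} show that $\tilde\Pi$ has a simple leading eigenvalue $\tilde\lambda$. It is close to $1$ and analytic in $\zeta$, and its eigenvector is close to $f_0$. We normalise this eigenvector $\tilde r$ by $l(\tilde r)=1$, so that $\|\tilde r\|\le2$. For real $\zeta$, $\log(\tilde\lambda/\lambda)=m(\Lambda_{\tau'}-\Lambda_\tau)$.

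\step2 We claim that
\begin{equation}\label{small}
\|\Pi\Delta\|+\|\Pi A\|\le C_Ng,\qquad\|\Pi\Delta^2\|+\|\Pi(\Delta+A)\|\le C_Ng^{3/2}.
\end{equation}
Each of these operators describes $k=2$ or $k=3$ consecutive periods of $m$ steps. The energy $W$ appears only in the second and third periods. There it involves no monomer of the given past, so it is at most $U_{km}$. Now
\[
|\e^{-W}-1|\le\min(W,1),\qquad\min(W,1)^2\le W^{3/2},\qquad|\e^{-W}-1+W|\le W^{3/2}.
\]
Let $\Gamma=\prod_{i\le k}\e^{|\zeta||\gamma(im)-\gamma((i-1)m)|}$. The norms in \eqref{small} are then bounded by $\av{U_{km}^q\Gamma}_{km}$, with $q=1$ and $q=3/2$ respectively. By Lemma~\ref{gauss}(a), $\av{\Gamma^4}_{km}\le C_0$. H\"older's inequality and Lemma~\ref{energy} give \eqref{small}. Since $l=\lambda^{-1}l\Pi$, the same bounds hold with $l$ in place of the first factor $\Pi$.

\step3 We have $\tilde\lambda\tilde r=\Pi\tilde r+\Delta\tilde r$. Applying $l$ gives $\tilde\lambda-\lambda=l(\Delta\tilde r)=O_N(g)$. Applying $\Pi$ then gives $(\lambda-\Pi)\Pi\tilde r=O_N(g)$. Since $\Pi\tilde r-\lambda r$ lies in the kernel of $l$, it follows that $\Pi\tilde r=\lambda r+O_N(g)$. Hence $\tilde r=r+\tilde\lambda^{-1}\Delta\tilde r+O_N(g)$. Substituting this and using \eqref{small},
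\[
\tilde\lambda-\lambda=l(\Delta r)+O_N(g^{3/2})=-l(Ar)+O_N(g^{3/2}).
\]
Finally, $W$ is a sum over $m$ times and over lags $j\in(\tau,\tau']$. The displacement over a loop is zero, and $l$ and $r$ are eigenvectors for any number of steps. So the term of $l(Ar)$ with a given time and lag equals $\lambda e_j(\zeta)$. Therefore $l(Ar)=\lambda m\sum_{\tau<j\le\tau'}e_j$, and both estimates follow.
\end{proof}

Write $\hat s_\tau=(d\sigma_\tau^2)^{1/2}$. This is the quantity that $s_\tau$ is meant to approximate.

\begin{proposition}\label{flow}
We have $\kappa\le C_Ng/\tau$ and $\sigma_{\tau'}^2=\sigma^2(1+O_N(g))$. With $\tau''=M^2\tau'$,
\begin{equation}\label{incr}
\hat s_{\tau''}^{\,d}-\hat s_{\tau'}^{\,d}=\bigl(s_{\tau''}^d-s_{\tau'}^d\bigr)\bigl(1+o(1)+O_N(g^{1/2})\bigr),
\end{equation}
where $o(1)\to0$ as $\tau'/\ell\to\infty$, uniformly in $M$, $\tau$, $\beta$ and $\eps$.
\end{proposition}

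\begin{proof}
The first two claims follow from Lemma~\ref{firstorder} and Cauchy's estimates. Apply that lemma to both $\tau'$ and $\tau''$, differentiate twice at $0$, and subtract:
\[
\sigma_{\tau''}^2-\sigma_{\tau'}^2=-\sum_{\tau'<j\le\tau''}\partial_1^2e_j(0)+O_N(g^{3/2})\sigma^2 .
\]
The lags up to $\tau'$, for which we have no Gaussian approximation, have cancelled.

For odd $j$, $e_j=0$. For even $j>\tau'$ we use Lemma~\ref{gauss}(b), \eqref{spec}, \eqref{quad} and the local limit theorem for $p_n(0)$. They give, uniformly on $|\zeta|\le1/(\sigma\sqrt j)$,
\[
e_j(\zeta)=2\beta j^{-b}(2\pi\sigma^2j)^{-d/2}\bigl(\e^{-j\sigma^2(\zeta,\zeta)/2}+o(1)\bigr).
\]
By Cauchy's estimates, $-\partial_1^2e_j(0)=(2+o(1))(2\pi)^{-d/2}\sigma^{2-d}\beta j^{\eps-1}$. Summing over even $j$,
\[
\sigma_{\tau''}^2-\sigma_{\tau'}^2=(1+o(1))(2\pi)^{-d/2}\sigma^{2-d}\beta\sum_{\tau'<j\le\tau''}j^{\eps-1}+O_N(g^{3/2})\sigma^2 .
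\]
The main term is at least $cg\sigma^2$. Both variances equal $\sigma^2(1+O_N(g))$, so the mean value theorem for $u\mapsto(du)^{d/2}$ gives \eqref{incr}.
\end{proof}

\subsection{Propagation of regularity}
\begin{proposition}\label{propagate}
There is $B=B(d)$ with the following property. Take $\delta$ from Lemma~\ref{gauss}, then $M$ large enough, then $C_*$ large enough. Then $\tau=1$ is regular. Moreover, there is $g_*>0$ such that $\tau'=M^2\tau$ is regular whenever $\tau$ is regular, $g\le g_*$ and $d\sigma_{\tau'}^2\ge1/2$.
\end{proposition}

\begin{proof}
The case $\tau=1$ is checked in the Appendix. For the induction step, note that $\tau'=M\ell$, $\ell'=M^2\ell$ and $N=M^2$. By Proposition~\ref{flow} we may assume that $\sigma'/\sigma$ is as close to $1$ as we wish, and likewise $\e^{\kappa m}$ for $m\le5M\ell'$. The new weight is
\[
V'=\bar V/\tilde\psi,\qquad\bar V=2+\tfrac14V+2\chi .
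\]
By {\bf (H1)}, $V/4\le\bar V\le5V$, $\pi(\bar V)\le11/2$ and $\bar V(\emptyset)\le11/2$. Notice that no lower bound on $\tilde\psi$ is required, except at the empty word.

\step1 By \eqref{eigen}, $\tilde\psi\le1+\omega V\le\bar V$, so $V'\ge1$. Also $\pi'(V')=\tilde\pi(\bar V)\le6$. Lemma~\ref{rankone} gives $\tilde\psi(\emptyset)\ge1-\omega$, so $V'(\emptyset)\le6$. The normalisation $\pi'(\chi')=1$ means that $\chi'=\chi/(\tilde\pi(\chi)\tilde\psi)$. Since $\tilde\pi(\chi)\ge1-\omega$, we get $\chi'\le V'$. This is {\bf (H1)}.

\step2 By \eqref{change}, for $F\ge0$ and $m\le5M\ell'$,
\begin{equation}\label{dom}
\av F'_m=\sup_x\frac{\e^{\kappa m}E_x[\e^{-W}F\,\bar V(x_m)]}{\bar V(x)}\le40\,\av F_m .
\end{equation}
In the same way, $\|K'_m\|'_\infty\le40\,\|K_{m-\tau'}\|_\infty\av1_{\tau'}$ for $\ell'\le m\le2\ell'$. Lemma~\ref{gauss} now gives {\bf (H2)}, {\bf (H4)} and the second half of {\bf (H3)} at scale $\tau'$, with a constant that depends only on $d$. We take $B$ larger than this constant and than the one needed at $\tau=1$.

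\step3 By \eqref{change} and \eqref{eigen}, for $\ell'\le m\le2\ell'$,
\[
\|K'_m-G'_m\|'_1=\sup_x\frac1{\bar V(x)}\sum_{y,z}\bigl|\e^{\kappa m}\tilde K_m(x;y,z)-\tilde\psi(x)\tilde\pi(y)\varphi'_m(z)\bigr|\,\bar V(y).
\]
By Lemma~\ref{rankone}, \eqref{eigen} and \eqref{smooth}, this is at most $\omega$. For large $M$ and small $g_*$ it is at most $\delta$, which completes {\bf (H3)}.

\step4 Lags that are near at scale $\tau'$ exceed $M\ell$, so they are far at scale $\tau$. By \eqref{dom} and the second part of Lemma~\ref{energy}, the left side of {\bf (H5)} at scale $\tau'$ is at most $CM^{14}g^2$. Since $g\le2g'$, {\bf (H5)} holds once $C_*\ge4CM^{14}$.
\end{proof}

\section{Proof of the main result}

\subsection{The running coupling stays small}
Fix $\eta'\in(0,1/4)$, small in terms of $\eta$. Choose the parameters as in Proposition~\ref{propagate}, with $M$ large in terms of $\eta'$. Decrease $g_*$ so that, for $g\le g_*$ and $\tau'=M^2\tau$, the relative error in \eqref{incr} is at most $\eta'$. Let $\tau_k=M^{2k}$, with running couplings $g_k$. We claim that if $\eps_0$ is small, then every $\tau_k$ is regular and
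\begin{equation}\label{induction}
\bigl|\hat s_{\tau_k}^{\,d}-s_{\tau_k}^d\bigr|\le\eta's_{\tau_k}^d,\qquad g_k\le C_0(\beta+\eps)\le g_* .
\end{equation}

The first bound in \eqref{induction} implies that $d\sigma_{\tau_k}^2\ge1/2$. It also implies the second bound, because
\begin{equation}\label{gbound}
g_k\le C_0\frac{\beta\tau_k^\eps}{s_{\tau_k}^d}\qquad\text{and}\qquad
\beta\tau^\eps\le\beta+\eps\beta\sum_{j\le\tau}j^{\eps-1}\le C_0(\beta+\eps)s_\tau^d .
\end{equation}
The scale $\tau_0=1$ is regular and $\hat s_1=1$. By Proposition~\ref{flow}, $|\hat s_{\tau_k}^{\,d}-s_{\tau_k}^d|\le\eta'$ for $k=0,1$, provided that $\beta$ is small.

Suppose that $\tau_0,\dots,\tau_k$ are regular and satisfy \eqref{induction}. Apply \eqref{incr} at each of these scales, with $\tau'=M^2\tau$, and add up. This gives the first bound in \eqref{induction} up to the index $k+2$. By Proposition~\ref{propagate}, $\tau_{k+1}$ is regular. The claim follows by induction.

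We also record that, by \eqref{sn} and \eqref{induction}, at each scale $\tau=\tau_k$,
\begin{equation}\label{slow}
1\le s_n/s_\tau\le1+C_Ng\qquad\text{for }\tau\le n\le N\ell .
\end{equation}

\subsection{The end-point}\label{endpoint}
If $n\le M^2$ and $\beta$ is small, then $\PP_n$ has a density close to $1$ with respect to simple random walk, $s_n$ is close to $1$, and $p_{n,s_n^2}=p_n$. Part 1) of Theorem~\ref{main} is then immediate.

Otherwise take $\tau=\tau_k$ with $\tau_{k+1}<n\le\tau_{k+2}$, so that $M\ell\le n\le M^3\ell$. By {\bf (H1)}, the identity $\pi(\chi)=1$, and Lemmas~\ref{gauss}(b) and~\ref{energy},
\begin{equation}\label{tv}
\sum_z\Bigl|E_\emptyset\bigl[\chi(x_n)\e^{-U_n}\one_{\{\gamma(n)=z\}}\bigr]-\varphi_n(z)\Bigr|
\le6\|K_n-G_n\|_1+6\av{U_n}_n\le o(1)+C_Ng ,
\end{equation}
where $N=n/\ell$ and $o(1)\to0$ as $N\to\infty$. The right side is as small as we wish when $M$ is large and $\eps_0$ is small. In particular, the normalising constant in \eqref{rep} is close to $1$, and the law of $D$ under $\PP_n$ is close to $\varphi_n$ in total variation.

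Since $\chi\e^{-U_n}\le V$ and $V(\emptyset)\le6$, Lemma~\ref{gauss} also gives
\[
\EE_n\e^{4|D|/(\sigma\sqrt n)}\le C_0,\qquad\max_z\PP_n(D=z)\le C_0(\sigma^2n)^{-d/2}.
\]
The first of these bounds converts closeness in total variation into closeness of second moments. So $\EE_n|D|^2/(d\sigma^2n)$ is close to $1$. Finally, $d\sigma^2/s_n^2$ is close to $1$ by \eqref{induction} and \eqref{slow}. By \eqref{smooth} we may replace $\varphi_n$ with $p_{n,s_n^2}$. This proves part 1). \qed

\subsection{The boundary of the diffusive phase}
Let $\eps=0$. By \eqref{gbound}, $g_k\to0$. Fix $q\ge1$ and apply \eqref{incr} with $\tau=\tau_k$ and $\tau'=\tau_{k+q}$, which is allowed for large $k$. Letting $k\to\infty$ and then $q\to\infty$ shows that
\[
\frac{\hat s_{\tau_{k+1}}^{\,d}-\hat s_{\tau_k}^{\,d}}{s_{\tau_{k+1}}^d-s_{\tau_k}^d}\longrightarrow1 .
\]
Since $s_n^d\sim a_d\beta\log n\to\infty$, we get $\hat s_{\tau_k}\sim s_{\tau_k}$.

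Now repeat Section~\ref{endpoint}, choosing $k$ so that $\tau_{k+q}<n\le\tau_{k+q+1}$. The errors in \eqref{slow} and \eqref{tv} vanish when $n\to\infty$ and then $q\to\infty$. This proves Theorem~\ref{critical}. \qed

\subsection{The force--extension law}
Take $h_0=1/(2M^2)$, so that $n(h)>\tau_2$ when $0<|h|\le h_0$. Choose $\tau=\tau_k$ with $\tau_{k+2}<n(h)\le\tau_{k+3}$. By \eqref{induction} and \eqref{slow}, $d\sigma^2/s_{n(h)}^2$ is close to $1$, and
\begin{equation}\label{hscale}
\frac{c}{M^5\ell}\le\sigma^2|h|^2\le\frac{C_0}{M^3\ell}.
\end{equation}

Let $u\in\R^d$ with $|u|\le2|h|$. Consider the stationary chain of memory $\tau$ with force $u$. Up to factors bounded uniformly in $n$, the law of its first $n$ steps is $(2d)^{-n}\e^{-\Phi_\tau+(u,D)-n\Lambda_\tau(u)}$. Jensen's inequality for this law, together with $\Phi\ge\Phi_\tau$, gives
\[
0\le\Lambda_\tau(u)-\Lambda(u)\le\sum_{j>\tau}e_j(u).
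\]
By \eqref{hscale}, Lemma~\ref{firstorder} applies at $u$ with $\tau'=M\ell$. It bounds the sum over $j\le M\ell$ by $C_Ng/\ell$, where $N=M^2$. For $j>M\ell$, \eqref{ej}, Lemma~\ref{gauss}(b) and $\Psi(u)\ge0$ give $e_j(u)\le C\beta\sigma^{-d}j^{\eps-2}$. These terms sum to at most $C_Ng/\ell$ as well. Combining this with \eqref{quad} and \eqref{hscale},
\[
\bigl|\Lambda(u)-\Lambda(0)-\tfrac12\sigma^2|u|^2\bigr|\le\rho\,\sigma^2|h|^2\qquad\text{for }|u|\le2|h|,
\]
where $\rho=CM^{-3/2}+C_Ng$ is as small as we wish. Taking $u=h$ gives the estimate on the free energy.

If $v\in\partial\Lambda(h)$ and $|w|=\sqrt\rho\,|h|$, then
\[
(v,w)\le\Lambda(h+w)-\Lambda(h)\le\sigma^2(h,w)+3\rho\,\sigma^2|h|^2 .
\]
Hence $|v-\sigma^2h|\le3\sqrt\rho\,\sigma^2|h|$. This proves part 2) of Theorem~\ref{main}. \qed

\appendix
\section{Standard estimates and the first scale}

\subsection{Operators close to a rank one projection}
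\begin{lemma}\label{kato}
There is an absolute constant $\delta_0>0$ with the following property. Let $P$ be a rank one projection on a finite-dimensional complex normed space, with $\|P\|\le7$, and let $\|A-P\|\le\delta_0$. Then $A$ has exactly one eigenvalue $\lambda$ of modulus larger than $1/4$. It is simple, it and its spectral projection $P_A$ depend analytically on $A$, and
\[
|\lambda-1|+\|P_A-P\|\le C_0\|A-P\|,\qquad\|A^j-\lambda^jP_A\|\le C_04^{-j}\quad(j\ge0).
\]
\end{lemma}

\begin{proof}
The resolvent $(z-P)^{-1}=P/(z-1)+(1-P)/z$ is bounded by an absolute constant outside the open discs of radius $1/4$ around $0$ and $1$. A Neumann series gives the same for $A$. Integrate $z^j(z-A)^{-1}$ over the two circles; see \cite[Chapter~II]{Kato}.
\end{proof}

\subsection{Simple random walk}
We use the following classical facts \cite[Chapter~2]{LL}. First, $p_n(z)\le C_0n^{-d/2}$, and $p_n(0)\sim2(d/2\pi n)^{d/2}$ along even $n$. Second, if $1\le n\le n'$ and $u\in\Z^d$ has the parity of $n'-n$, then
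\begin{equation}\label{smooth}
\sum_z|p_n(z-u)-p_{n'}(z)|\le C_0\Bigl(\frac{|u|}{\sqrt n}+\frac{n'-n}n\Bigr).
\end{equation}

For $\tau=1$ we have $\Phi_\tau=0$. The chain is then simple random walk, with $\chi=1$, $d\sigma^2=1$ and $\ell=M$. Take $V=1$. Condition {\bf (H1)} is trivial. Condition {\bf (H2)} and the second half of {\bf (H3)} hold with a constant $C_0$. By \eqref{smooth}, $\|K_m-G_m\|_1\le C_0M^{-1/2}\le\delta$ for large $M$.

For ordered times $t_1\le\dots\le t_4$, the equation defining $Q$ holds with probability at most $C_0(1+\max(t_2-t_1,t_4-t_3))^{-d/2}$. Summing gives {\bf (H4)} with a constant $C_0$, since $d\le3$. Finally, $U_m\le\beta m^2$ and $g\ge\beta$, so {\bf (H5)} holds as soon as $C_*\ge(5M^2)^4$. \qed

\end{document}
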